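\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\J}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\sC}{\mathsf C}
\newcommand{\sff}{\mathsf f}
\newcommand{\kk}{\mathfrak k}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\title[Smooth minimal submanifolds in every codimension]{Random gluing of spheres and the existence of smooth minimal submanifolds in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed Riemannian $n$-manifold contains infinitely many smooth, closed, immersed minimal submanifolds of each dimension $3\le k\le n-1$. They can be chosen connected and equidistributed in the Grassmann bundle. Nothing is assumed about the metric. For generic metrics and $2k<n$ they are embedded. The proof glues a large number of small spheres along a random hypergraph.
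\end{abstract}

\maketitle

\section{Introduction}

In \cite{Almgren}, Almgren proved that a closed Riemannian manifold $M^n$ carries a nonzero stationary integral varifold of every dimension $k<n$. The objects one really wants are minimal submanifolds. In codimension one they exist up to a small singular set, by the following theorem. Guaraco \cite{Guaraco} gave a second proof of it through the Allen-Cahn equation.

\begin{theorem*}[\cite{Almgren,Pitts,SchoenSimon,Guaraco}]
A closed Riemannian manifold of dimension $n\ge3$ contains a minimal hypersurface which is smooth and embedded away from a set of dimension at most $n-8$.
\end{theorem*}

Closed geodesics are classical, and for surfaces there are parametric methods \cite{SacksUhlenbeck,PigatiRiviere,ChengZhou}. Much less is known when $3\le k\le n-2$. The phase transition approach has been carried to codimension two \cite{PigatiStern}, but like Almgren's it ends with a stationary integral varifold. Such a varifold is smooth on a dense open subset of its support \cite{Allard}, and almost everywhere regularity in Euclidean space and round spheres was announced recently \cite{OpenAI}. As far as we know, it has been open whether a general closed manifold contains even one smooth closed minimal submanifold of such a dimension.

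We answer this question. Let $G$ be the bundle of $k$-planes tangent to $M$, with its uniform probability measure $dG$.

\subsection*{Theorem A}
{\it Let $M^n$ be a closed connected Riemannian manifold and let $3\le k\le n-1$. There are smooth minimal immersions $\Sigma_j\to M$ of closed connected $k$-manifolds such that, for every continuous $\varphi:G\to\R$,
$$\lim_{j\to\infty}\frac1{\operatorname{Vol}(\Sigma_j)}\int_{\Sigma_j}\varphi(x,T_x\Sigma_j)=\int_G\varphi\,dG.$$}

Finitely many submanifolds cannot equidistribute, so we obtain a version of Yau's conjecture in every codimension.

\subsection*{Corollary B}
{\it For $3\le k\le n-1$, every closed Riemannian $n$-manifold contains infinitely many smooth closed connected immersed minimal $k$-submanifolds with distinct images. Their tangent planes are dense in $G$.}

\medskip

White \cite{White} proved that, for a Baire generic metric in any conformal class, every simple minimal immersion of a closed manifold is self-transverse. A minimal immersion of a closed connected manifold covers a simple one, and the covering does not change the averages in Theorem A. This gives

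\subsection*{Corollary C}
{\it If $3\le k<n/2$, then for a generic metric in any conformal class the submanifolds of Theorem A can be chosen embedded.}

\medskip

For embedded hypersurfaces and $3\le n\le7$, infinitude is due to Song \cite{Song}, and equidistribution for generic metrics to Marques-Neves-Song \cite{MNS}. Theorem A does not contain these results, since our submanifolds are in general only immersed. They also have very large volume and are not produced by min-max, so we prove nothing about the regularity of Almgren's varifolds. The case $k=2$ is not treated.

\subsection*{Technical remark}
Existence proofs by min-max find a weak solution and then study its singularities. We start instead from a diffuse stationary varifold, which is available in every metric, and approximate it by objects that are smooth by construction.

Several ideas are borrowed. Gluing spheres by necks, and bending a sheet by means of many small necks, go back to Kapouleas \cite{Kapouleas,KapouleasYang}. Closing up a submanifold from an equidistributed supply of pieces is the strategy of Kahn-Markovi\'c \cite{KahnMarkovic}. Our local model is obtained by adding ends to a catenoid, as in Fakhi-Pacard \cite{FakhiPacard}. The collective effect of the necks is a capacity term in the sense of Cioranescu-Murat \cite{CioranescuMurat}. In the linear theory we use velocity averaging \cite{DLM} and the weighted estimate of Combes-Thomas \cite{CombesThomas}. The main new point is that the capacity term forces all the spheres to move together along one vector field of $M$. This reduces the linearized problem to an elliptic system on $M$.

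\subsection*{Organization}
In Section \ref{prelim} we fix notation.

In Section \ref{pieces} we describe the two kinds of pieces and sketch the proof.

In Section \ref{random} we choose the pieces at random.

In Section \ref{spring} we solve a model of the linearized equation.

In Section \ref{gluing} we build an approximate solution and invert its linearization.

In Section \ref{final} we prove Theorem A. The local model is constructed in an appendix (Section \ref{appendix}).

\section{Notation and preliminaries}\label{prelim}

\subsection{Notation}
We embed $M$ isometrically in some $\R^D$ and regard vector fields along submanifolds as $\R^D$-valued. A plane is identified with the orthogonal projection onto it.

\medskip
\begin{tabular}{ll}
$m$ & the number $k+2$\\
$\pi$ & the nearest point projection onto $M$\\
$\kk$ & the space of Killing fields of $M$\\
$H$ & the mean curvature vector\\
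$X^\perp$ & the normal component of $X$\\
$\Gamma$ & the decaying solution of $-\Delta\Gamma=\delta_0$ in $\R^k$\\
$\chi$ & a cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$
\end{tabular}

\subsection{Planar ends}\label{ends}
Let $\J^k$ be a complete minimal submanifold immersed in $\R^n$. It has \emph{planar ends} if, outside a compact core, it consists of finitely many graphs over affine planes $\gamma_a+P_a$, of functions with values in $P_a^\perp$ and
$$h_a(x)=\sff_a\Gamma(x)+O(|x|^{1-k}).$$
Such expansions may always be differentiated. The vector $\sff_a$ is the \emph{force} of the end. It is minus the flux of the conormal, so $\sum\sff_a=0$.

Let $L$ be the Jacobi operator, applied to the normal part of a field. Let $C^{j,\alpha}_\beta$ be the weighted H\"older space of normal fields decaying like $|x|^{-\beta}$. For $0<\beta<k-2$, the operator $L:C^{2,\alpha}_\beta\to C^{0,\alpha}_{\beta+2}$ is Fredholm of index zero. Its kernel is independent of $\beta$ and represents its cokernel \cite{LockhartMcOwen}. We call $\J$ \emph{nondegenerate} if this kernel is trivial.

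In that case each $\mathbf u=(u_a)\in\bigoplus P_a^\perp$ determines a Jacobi field which, written on the ends as a variation of $h_a$, satisfies
\begin{equation}\label{jacobi}
\phi=u_a-(\sC\mathbf u)_a\Gamma+O(|x|^{1-k}).
\end{equation}
This defines the \emph{capacity matrix} $\sC$. It is symmetric by Green's formula. It annihilates the \emph{translations}, by which we mean the vectors $(P_a^\perp X)_a$ with $X\in\R^n$. By the implicit function theorem, $\J$ extends to a smooth family parametrized by nearby $(\gamma_a,P_a)$. The derivative of $\sff=(\sff_a)$ with respect to the normal components of $\gamma$ is $-\sC$.

\subsection{Second variation}\label{secvar}
Let $V$ be a finite measure on $G$. Denote by $\cQ(X,Y)$ the mixed derivative at $t=t'=0$ of the mass of the image of $V$ under $x\mapsto\pi(x+tX+t'Y)$. Then $\cQ(X,Y)=\int q\,dV$, where $q$ is smooth in $(x,P)$ and bilinear in $(X,\nabla X)$ and $(Y,\nabla Y)$.

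Suppose $V$ is stationary. Let $\Theta$ be the symmetric part of $\nabla X$, $\Theta_P$ its restriction to $P$, and $e_i$ an orthonormal basis of $P$. The usual formula can be written
\begin{equation}\label{Q}
\cQ(X,X)=\int(\operatorname{tr}\Theta_P)^2-2|\Theta_P|^2+\sum_i\big(|\nabla_{e_i}X|^2-\operatorname{Rm}(X,e_i,e_i,X)\big)\,dV,
\end{equation}
and $\kk\subset\ker\cQ$. The symbol of $\cQ$ is the fibre integral of $|P\xi|^2|P^\perp X|^2$. Thus $\cQ$ is strongly elliptic when $V$ has a smooth positive density.

\section{Junctions and blocks}\label{pieces}

The first kind of piece is a Euclidean model, which we call a \emph{junction}. A catenoid would not do, because sliding it parallel to its ends gives decaying Jacobi fields. The following is proved in Section \ref{appendix}.

\subsection{Proposition}\label{junction}
{\it There are a nonempty open set $\mathcal O$ of $m$-tuples $(\gamma_a,P_a)$ of points and $k$-planes in $\R^n$, and a smooth family of connected nondegenerate minimal submanifolds $\J(\gamma,P)$ with $m$ planar ends over $\gamma_a+P_a$, such that
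\begin{enumerate}
\item[(i)] the $P_a$ are distinct, and any $m-1$ of them intersect only at $0$;
\item[(ii)] $\sC\ge0$, and its kernel consists exactly of the translations.
\end{enumerate}}

The pieces of the second kind are spheres in $M$, which we call \emph{blocks}.

\subsection{Proposition}\label{blocks}
{\it There is a smooth family of embedded $k$-spheres $S_y\subset M$, parametrized by a closed connected manifold $\mathcal Y$ with a smooth positive probability measure $dy$, such that
\begin{enumerate}
\item[(i)] the map $(y,x)\mapsto(x,T_xS_y)$ from $Z=\{(y,x):x\in S_y\}$ to $G$ is a submersion;
\item[(ii)] the varifold $V=\int S_y\,dy$ is stationary, and $\ker\cQ=\kk$.
\end{enumerate}
Moreover $V$ can be taken, up to a constant factor, as close to $dG$ as we wish.}

\begin{proof}
Call a smooth density $\varrho>0$ on $G$ admissible if $\int\varrho(x,P)P\,dP=\frac kn\operatorname{Id}$ at every $x$. Then $\varrho\,dG$ is stationary. Among the admissible densities in a small neighborhood of $1$, choose one for which $\ker\cQ$ has least dimension. Let $X$ lie in this kernel.

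If $\varrho'$ is smooth and $\int\varrho'P\,dP=0$ at every $x$, then $\varrho+t\varrho'$ is admissible for small $t$. Its form is $\cQ+t\cQ'$, where by \eqref{Q}
$$\cQ'(X,X)=\int\varrho'\big((\operatorname{tr}\Theta_P)^2-2|\Theta_P|^2\big)\,dG.$$
For small $t\neq0$, the nullity of $\cQ+t\cQ'$ is at most that of the restriction of $\cQ'$ to $\ker\cQ$. So $\cQ'(X,X)=0$ for every such $\varrho'$. This says that at each point $(\operatorname{tr}\Theta_P)^2-2|\Theta_P|^2$ is a linear function of the projection $P$.

Diagonalize $\Theta$, with eigenvalues $\lambda_i$. Evaluate on the plane spanned by $\cos\theta\,e_1+\sin\theta\,e_2$ and $k-1$ other eigenvectors. The coefficient of $\cos4\theta$ is $-(\lambda_1-\lambda_2)^2/8$, and it must vanish. Hence $\Theta=f\operatorname{Id}$ for a function $f$. By \eqref{Q} and the identity
$$\int|\nabla X|^2-\operatorname{Ric}(X,X)=\int2|\Theta|^2-(\operatorname{div}X)^2,$$
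the number $\cQ(X,X)$ is a positive multiple of $k(k-n)\int f^2$. So $f=0$ and $X\in\kk$.

Let $\mathcal Y$ be the bundle of flags $P\subset\Pi\subset T_xM$ with $\dim P=k$ and $\dim\Pi=k+1$, weighted by $\varrho(x,P)$. To a flag associate the ellipsoid in $\Pi$ with $k$ semiaxes $r$ along $P$ and last semiaxis $\eta r$, mapped to $M$ by $\exp_x$. In the limit $r=0$ the map in (i) is equivariant on each fibre. So it is a submersion for small $r$, and the normalized average $V_{\eta,r}$ has a density that depends smoothly on $r\geq 0$. The density of $V_{\eta,0}$ is the convolution of $\varrho$ with a measure that concentrates as $\eta\to0$. Thus $V_{\eta,r}$ can be made arbitrarily $C^\infty$-close to $\varrho\,dG$.

The condition that $x\mapsto\pi(x+X)$ push $V_{\eta,r}$ to a stationary varifold is a quasilinear system $\mathcal E(X)=0$. For $\varrho\,dG$ in place of $V_{\eta,r}$ it is solved by $X=0$, with a linearization that is elliptic and self-adjoint with kernel $\kk$. The implicit function theorem gives a small smooth $X$ with $\mathcal E(X)=K\in\kk$. The first variation of any varifold along $K$ vanishes, and this gives $\|K\|^2\le o(1)\|K\|^2$. Hence $K=0$.

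Take as $S_y$ the images of the ellipsoids. The nullity of $\cQ$ does not increase under small perturbations, so (ii) holds.
\end{proof}

\subsection{Coupling the blocks}
Fix such a family. Give $Z$ the product $dz$ of $dy$ and the volume of $S_y$, and disintegrate it over the fibres $Z_x$ of $Z\to M$. Write $P(z)$ for the tangent plane at $z$. A \emph{section} is a field $u(z)\in P(z)^\perp$. Each vector field $X$ on $M$ gives a section $X^\perp$. Stationarity says that the section $H$ is orthogonal to all of these.

Let $\Omega$ be the space of
$$\nu=(x,A,\gamma,z_1,\dots,z_m),$$
where $A:\R^n\to T_xM$ is an isometry, $\gamma\in(\R^n)^m$ and $z_a\in Z_x$. It has a product measure $d\nu$. Fix a smooth $w\ge0$ with compact support in $\mathcal O$ and with $\{w>0\}$ nonempty and connected. Put
$$W_0(\nu)=w\big(\gamma,A^{-1}P(z_1),\dots,A^{-1}P(z_m)\big).$$
On the support of $W_0$, let $\sff(\nu)$ and $\sC(\nu)$ be the forces and the capacity of the corresponding junction, carried to $T_xM$ by $A$. For a section $u$ write $u(\nu)=(u(z_a))_a$.

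\subsection{Lemma}\label{balance}
{\it There is a smooth function $W$ on $\Omega$, with $W_0\le W\le CW_0$, such that for every section $v$
\begin{equation}\label{bal}
\int W\la\sff(\nu),v(\nu)\ra\,d\nu=-\int_Z\la H,v\ra\,dz.
\end{equation}
Define $B$ by $\la Bu,v\ra=\int W\la\sC u(\nu),v(\nu)\ra d\nu$. Then $B=B_0-B_1$, where $B_0$ is a smooth positive definite endomorphism and $B_1$ acts on each $Z_x$ by a smooth kernel. Moreover $BX^\perp=0$ for all $X$, and
\begin{equation}\label{gap}
\inf_{X\in L^2}\|u-X^\perp\|^2\le C\la Bu,u\ra.
\end{equation}}

\begin{proof}
Consider the form $\int W\la\mathsf Au(\nu),v(\nu)\ra d\nu$, where $W$ is any smooth weight comparable to $W_0$ and $\mathsf A$ is either $\sC$ or $\sff\otimes\sff$. After integration in $\gamma$ the matrix $W\mathsf A$ is nonnegative. Wherever the weight is not identically zero, its kernel is the space of translations. For $\sff\otimes\sff$ this is because $\partial_\gamma\sff=-\sC$.

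The diagonal terms of the form give an endomorphism $T_0$, and the other terms a smooth kernel $-T_1$ on each fibre. By Proposition \ref{junction}(i), a vector with exactly one nonzero entry is not a translation. Since every plane occurs for some $A$, we get $T_0>0$.

Let $u$ be in the kernel of $T=T_0-T_1$ on $Z_x$. Then $u$ is smooth, and $u(\nu)$ is a translation by some vector $X(\nu)$ whenever $W(\nu)>0$. Any $m-1$ entries determine $X(\nu)$. So $X(\nu)$ depends only on the planes, and is locally independent of each of them. It is therefore constant on the $SO(n)$-orbit of the set of planes occurring in $\{w>0\}$, which is connected. The first plane takes every value there, so $u=X^\perp$.

Thus the kernel of $T$ on $Z_x$ is $T_xM$ for every $x$. It follows that $T$ has a uniform spectral gap, and that its inverse on the complement of the kernel preserves smoothness.

Apply this to $W_0\,\sff\otimes\sff$. It gives a smooth section $\phi$ with $T\phi=-H$. Set $W=W_0(C_0+\la\sff,\phi(\nu)\ra)$ with $C_0$ large. The term $C_0W_0$ contributes nothing to \eqref{bal}, because $A\mapsto-A$ preserves $W_0$ and reverses $\sff$. This proves \eqref{bal}. The remaining assertions are the case $\mathsf A=\sC$.
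\end{proof}

\subsection{Sketch of the proof of Theorem A}
Take a small $\tau>0$ and a very fine finite sample of blocks. At about $\tau^{1-k}$ places on each block, where $m$ blocks almost meet, insert a junction of size $\tau$. It pulls on each of them with a force of order $\tau^{k-1}$. If the places are chosen at random with density $W$, then by \eqref{bal} these forces cancel the mean curvature of every block.

A junction also resists relative displacements of its ends, like a spring of stiffness $\tau^{k-2}\sC$. Together the springs act on the blocks as the large operator $B/\tau$. By \eqref{gap}, the only displacements they allow come from vector fields of $M$, and on those the linearized equation is governed by $\cQ$.

\section{A random configuration}\label{random}

\subsection{Scales}
From now on $\tau$ is small and constants $C$ are independent of it. The letter $c$ denotes a positive exponent depending only on $k$, which may decrease from line to line. We fix $\e\ll c$, and then a H\"older exponent $\alpha\ll\e$. Put
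$$b=\tau^{1-\frac1{2k}},\quad\ell=\tau^{1-\frac1k},\quad d=\tau^{\frac7{12}},\quad s=\tau^{\frac12},\quad\rho=s\tau^{-\e},\quad R=s\tau^{-2\e}.$$
Since $k\ge3$, we have $\tau\ll b\ll\ell\ll d\ll s\ll\rho\ll R$. Note that $(b/\ell)^k=\tau^{1/2}$ and $(\ell/d)^k\le\tau^{1/4}$.

\subsection{Sampling the blocks}
Divide $\mathcal Y$ into $N=\tau^{-O(1)}$ cells of equal measure and diameter at most $\tau^2$ (see \cite{GiganteLeopardi}), and choose one block in each cell. Let $\cS$ be the disjoint union of these blocks, and let $\mu$ be $N^{-1}$ times its volume measure. Norms and inner products on $\cS$ refer to $\mu$.

Projecting each block onto the representative of its cell gives a map $\mathfrak p:Z\to\cS$ that moves points by $O(\tau^2)$. A normal field $u$ on $\cS$ pulls back to a section $\tilde u$. On both $\cS$ and $Z$, the symbols $\nabla$ and $\Delta$ refer to the normal connection along the blocks, and
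$$\|u\|_s^2=\|u\|^2+\tau\|\nabla u\|^2.$$
The norms of $u$ and $\tilde u$ are comparable.

The part of $\cS$ in a ball of $M$ of radius $\lambda\ge\tau^2$ has measure at most $C\lambda^n$. We use this together with the Sobolev inequality on balls,
\begin{equation}\label{sob}
\Big\|\sup_{B_\lambda(\cdot)}|Y|\Big\|_{L^2(M)}\le C\sum_{j\le n}\lambda^j\|\nabla^jY\|_{L^2(M)},
\end{equation}
to restrict to $\cS$ vector fields that are smooth at scale $\lambda$.

Fix a smooth radial $\varphi\ge0$ of integral one, supported in the unit ball of $\R^k$. Put $\varphi_d=d^{-k}\varphi(\cdot/d)$ and $\Gamma_d=\Gamma-\Gamma*\varphi_d$. Both vanish outside the ball of radius $d$. We use them as kernels on each block, by evaluating at the intrinsic distance and multiplying by normal parallel transport. Call the resulting operators $\sigma$ and $\Gamma_d$. Then $\sigma$ is symmetric and
$$\|\sigma u-u\|\le C(d/s)\|u\|_s.$$
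Also $\Delta\Gamma_d=\sigma-\operatorname{Id}$, up to a kernel that is $O(\operatorname{dist}^{2-k})$ and supported in $\operatorname{dist}\le d$.

\subsection{Sampling the junctions}
Fix a connection on the bundle $Z\to M$. For $\nu\in\operatorname{supp}W$ let $e_\nu=\exp_x\circ A$. Transport $z_a$ along the geodesic from $x$ to $e_\nu(\tau\gamma_a)$, obtaining $z_a^\tau$. The points $p_{\nu,a}=\mathfrak p(z_a^\tau)$ are the \emph{ends} of $\nu$.

Read these points, and the tangent planes of $\cS$ at them, in the chart $e_\nu$, and magnify by $1/\tau$. We get an element of $\mathcal O$ within $O(\tau)$ of $(\gamma,A^{-1}P(z_a))$. Let $\J_\nu$ be its junction, scaled back by $\tau$. Let $\sff_\nu$ and $\sC_\nu$ be the forces and capacity of the unscaled junction, carried by the chart to the normal spaces at the ends.

For a finite set $\mathcal N$ of such $\nu$, put $l_\nu u=(\sigma u(p_{\nu,a}))_a$ and
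$$\cB u=\tau^{k-2}\sum_{\nu,a}\varphi_d(\cdot,p_{\nu,a})(\sC_\nu l_\nu u)_a,\qquad\cM=-\Delta+\cB.$$
Thus $\la\cB u,v\ra=N^{-1}\tau^{k-2}\sum_\nu\la\sC_\nu l_\nu u,l_\nu v\ra$, and $\cB\ge0$.

\subsection{Proposition}\label{config}
{\it For small $\tau$ there is a finite set $\mathcal N$ such that
\begin{enumerate}
\item[(a)] on each block the ends are $10b$-separated, and a ball of radius $\lambda$ contains at most $C(\log^2\tau+(\lambda/\ell)^k)$ of them;
\item[(b)] $\big|H+\tau^{k-1}\sum_{\nu,a}\varphi_d(\cdot,p_{\nu,a})\sff_{\nu,a}\big|\le\tau^c$ on $\cS$;
\item[(c)] $|\tau\la\cB u,v\ra-\la B\tilde u,\tilde v\ra|\le\tau^c\|u\|_s\|v\|_s$ for all $u,v$.
\end{enumerate}}

\medskip
We need a simple form of the averaging lemma of \cite{DLM}. It says that averages over $Z_x$ are regular in $x$, although $u$ is controlled only along the blocks.

\subsection{Lemma}\label{averaging}
{\it Let $(x,w)$ be local coordinates on $Z$, with $w$ along the fibres, and let $\theta$ be smooth with compact support. For $|h|\le s$,
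$$\Big\|\int\theta(x,w)\big(u(x+h,w)-u(x,w)\big)dw\Big\|_{L^2(dx)}\le C(|h|/s)^{1/6}\|u\|_s.$$}

\begin{proof}
We may absorb $\theta$ into $u$, at the cost of an error $O(|h|\|u\|)$. By Proposition \ref{blocks}(i), we may assume that the slopes $p_{ij}$ of the tangent plane are among the coordinates $w$. The vector fields tangent to the blocks then give, for $1\le i\le k$,
$$\Big(\partial_{x_i}+\sum_{j>k}p_{ij}\partial_{x_j}\Big)u=f_i+\operatorname{div}_wg_i,\qquad\|f_i\|+\|g_i\|\le C\|u\|_s/s.$$
Take the Fourier transform in $x$. For each $\xi$ there is an $i$ such that the set of $w$ with $|\xi_i+\sum_j p_{ij}\xi_j|\le\lambda|\xi|$ has measure at most $C\lambda$. Cut off this set smoothly, and on its complement use the equation and integrate by parts in $w$. With norms in $L^2(dw)$, and $\lambda\le1$,
$$\Big|\int\hat u\,dw\Big|\le C\lambda^{1/2}\|\hat u\|+C\lambda^{-2}|\xi|^{-1}(\|\hat f\|+\|\hat g\|).$$
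For $s|\xi|\ge1$ take $\lambda=(s|\xi|)^{-1/3}$, which gains a factor $(s|\xi|)^{-1/6}$. Plancherel's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{config}]
Take a Poisson process on $\Omega$ with intensity $N\tau^{1-k}W\,d\nu$. Its ends have intensity at most $C\ell^{-k}$ per unit volume on each block. Each estimate below fails with probability smaller than any power of $\tau$. We may therefore impose it at all points of a $\tau^2$-net in $\cS$, and hence everywhere.

The counting bound in (a) is the Poisson tail estimate. By \eqref{bal}, the sum in (b) has mean $-H+O(d)$. Its terms are bounded by $C(\ell/d)^k\le C\tau^{1/4}$, so Bernstein's inequality gives (b).

The operator $\tau\cB$ is a Poisson sum of nonnegative operators of norm at most $C\tau^{1/4}$, and its mean is bounded. Rounding the ends to the net changes it by $O(\tau^2/d)$ and puts all the terms in a space of dimension $\tau^{-O(1)}$. The matrix Bernstein inequality \cite{Tropp} then shows that $\tau\cB$ differs from its mean by $O(\tau^{1/9})$ in operator norm.

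In the mean we may drop $\sigma$, with an error $O(d/s)\|u\|_s\|v\|_s$. Up to $O(\tau)\|u\|\|v\|$, what remains is
$$\sum_{a,a'}\int W\big\la\sC_{aa'}\tilde u(z_{a'}^\tau),\tilde v(z_a^\tau)\big\ra\,d\nu.$$
The terms with $a=a'$ give $\la B_0\tilde u,\tilde v\ra+O(\tau)\|u\|\|v\|$. In the other terms, take as integration variables the fibre coordinates $w,w'$ of the two points and their displacements $\tau h,\tau h'$ from $x$. They become integrals of $\tilde u(x+\tau h',w')\tilde v(x+\tau h,w)$ against a smooth kernel. Lemma \ref{averaging} removes the displacements, with an error $O((\tau/s)^{1/6})\|u\|_s\|v\|_s$, and leaves $-\la B_1\tilde u,\tilde v\ra$. This proves (c).

It remains to separate the ends. Call two points of the process \emph{close} if they have ends within distance $10b$ on the same block. Delete every point that is close to another. Two ends of the same $\nu$ never lie on one block, because their tangent planes differ.

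Fix a ball of radius $d$ on a block. The expected number of close pairs having an end in it is $\beta\le C(d/\ell)^k(b/\ell)^k$. The probability that there are $j$ disjoint such pairs is at most $\beta^j/j!$. Each point is close to at most $C\log^2\tau$ others. So the number of deleted ends in the ball is at most $C(1+\beta)\log^4\tau\le\tau^{1/5}(d/\ell)^k$. Hence the deletion changes the sum in (b) by $O(\tau^{1/5})$. By Schur's test it changes $\tau\cB$ by $O(\tau^{1/5})$ in operator norm.
\end{proof}

We fix $\mathcal N$. By (a), $\tau\cB$ is bounded on $L^\infty$. Since $\sC_\nu$ annihilates translations, a vector field $Y$ on $M$ satisfies
\begin{equation}\label{soft}
\la\sC_\nu l_\nu Y^\perp,l_\nu Y^\perp\ra\le Cd^2\|Y\|^2_{C^1(B_{2d}(x))}.
\end{equation}
Put $E(u)=\la\cM u,u\ra+\|u\|^2$. The next lemma says that a field of bounded energy is close to a vector field of $M$.

\subsection{Lemma}\label{poincare}
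{\it Let $s\le\lambda\le1$. For each normal field $u$ on $\cS$ there is a vector field $Y$ on $M$ such that, for all $j\geq 0$,
$$\|u-Y^\perp\|\le C\lambda E(u)^{1/2},\qquad\|Y\|_{H^{j+1}}\le C_j\lambda^{-j}E(u)^{1/2},\qquad\|Y\|_{H^j}\le C_j\lambda^{-j}\|u\|.$$}

\begin{proof}
Give vector fields the inner product $\la X^\perp,X'^\perp\ra_Z$. Write $\tilde u=X_0^\perp+v$, with $v$ orthogonal to all $X^\perp$. Let $\mathcal A$ be the self-adjoint elliptic operator of the form $\|\nabla X^\perp\|_Z^2+\|X^\perp\|_Z^2$. Let $Y$ be the spectral projection of $X_0$ to $\{\mathcal A\le\lambda^{-2}\}$. The last inequality of the lemma is then clear.

Put $a=\|\nabla u\|+\|u\|$. Substituting $X_0^\perp=\tilde u-v$ and integrating by parts along the blocks, we get
$$|\la X_0,\mathcal AX\ra|\le Ca\|X\|_{H^1}+C\|v\|\|X\|_{H^2}.$$
Taking $X=Y$ and then $X=\mathcal A^{-1}(X_0-Y)$ gives
\begin{equation}\label{YY}
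\lambda\|Y\|_{H^1}+\|X_0-Y\|\le C(\lambda a+\|v\|).
\end{equation}
In view of \eqref{sob}, it suffices to prove that $\|v\|^2\le C\tau E(u)$.

Use \eqref{YY} with $\lambda=s$, and let $u_1=u-Y^\perp$. Then
$$\|u_1\|_s^2+\tau\|Y\|_{H^1}^2\le C(\tau a^2+\|v\|^2).$$
By \eqref{gap}, the identity $BY^\perp=0$, Proposition \ref{config}(c) and \eqref{soft},
\begin{align*}
\|v\|^2&\le C\tau\la\cB u_1,u_1\ra+C\tau^c(\tau a^2+\|v\|^2)\\
&\le C\tau\la\cB u,u\ra+Cd^2\|Y\|_{H^1}^2+C\tau^c(\tau a^2+\|v\|^2).
\end{align*}
As $d^2=\tau^{7/6}$, the terms containing $\|v\|^2$ can be absorbed.
\end{proof}

\section{The spring equation}\label{spring}

\subsection{Conventions}\label{conv}
We write $A\lesssim A'$ for $A\le C\tau^{-C'\alpha}A'$, where $C'$ depends only on $n$. This absorbs logarithms of $\tau$. From here on, a pointwise bound on a forcing term or on a second derivative includes the same bound for its scale invariant $C^{0,\alpha}$ seminorm on balls of radius $\tau$. With this convention, Schauder estimates hold with $\lesssim$ at every scale between $\tau$ and $1$.

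For vector fields on $M$ put
$$X^*(x)=\|X\|_{C^{2,\alpha}(B_\rho(x))},\qquad Y^\#(x)=\sup_{B_\rho(x)}\big(|Y|+\rho|\nabla Y|+\rho^2|\nabla^2Y|\big).$$
In Section \ref{gluing} the effect of moving the whole configuration along $X$ will be described by a linear map $\Lambda$, from vector fields on $M$ to normal fields on $\cS$, with
\begin{equation}\label{Lambda}
|\Lambda X|\lesssim X^*,\qquad|\la\Lambda X,Y^\perp\ra-\cQ(X,Y)|\lesssim\tau^\e\int_MX^*Y^\#.
\end{equation}
In this section $\Lambda$ is any linear map with these properties.

\subsection{Proposition}\label{model}
{\it There is a linear map $f\mapsto(u,X,K)$, with $K\in\kk$, which solves
$$\cM u+\Lambda X+K^\perp=f\quad\text{on }\cS.$$
If $|f|\le1$, then
$$\tau^{-1}|u|+s^{-1}|\nabla u|+|\nabla^2u|+\|X\|_{C^{2,\alpha}}+|K|\lesssim\tau^{-C'\e},$$
with $C'$ depending only on $n$.}

\begin{proof}
For $x_0\in M$ consider the weight
$$\psi(x)=\big(1+|x-x_0|^2/(nR)^2\big)^{-(n-\e)/4}.$$
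It satisfies $|\nabla\log\psi|\le1/(2R)$ and $|\nabla^j\psi|\le C_jR^{-j}\psi$. Also $\psi^2$ is a Muckenhoupt $A_2$ weight, uniformly in $x_0$ and $\tau$. The operators below do not depend on $x_0$, and the estimates are uniform in it.

\smallskip
\emph{Step 1: the ambient part.} Let $\mathsf m$ be a mollifier at scale $\rho$ on vector fields. Define $(X,K)$, with $X\perp\kk$ and $K\in\kk$, by
\begin{equation}\label{amb}
\cQ(X,Y)+\la K^\perp,Y^\perp\ra_Z=\la f,(\mathsf mY)^\perp\ra\qquad\text{for all }Y.
\end{equation}
This is uniquely solvable because $\ker\cQ=\kk$. The right side is the pairing of $Y$ with a field $g$ such that $\|\psi\nabla^jg\|\le C\rho^{-j}\|\psi f\|$. Pseudodifferential operators of order zero are bounded on $L^2(\psi^2)$ by \cite[Chapters V and VI]{Stein}. Together with \eqref{sob} and \eqref{Lambda}, this gives
\begin{equation}\label{Xbound}
\|\psi X^*\|+|K|\|\psi\|+\|\psi f'\|\lesssim\|\psi f\|,\qquad f':=f-\Lambda X-K^\perp.
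\end{equation}

\smallskip
\emph{Step 2: the remainder.} Solve $(\cM+R^{-2})u=f'$. Put $v=\psi u$ and $E_R=\la\cM v,v\ra+R^{-2}\|v\|^2$. We claim that
\begin{equation}\label{CT}
E_R\le C\la f',\psi^2u\ra.
\end{equation}
Indeed $\la\nabla u,\nabla(\psi^2u)\ra\ge\|\nabla v\|^2-\frac14R^{-2}\|v\|^2$. Near a junction $\psi$ is constant up to a relative error $O(d/R)$. Since $\sC_\nu\ge0$, the Cauchy-Schwarz inequality gives
$$\la\cB u,\psi^2u\ra\ge\tfrac12\la\cB v,v\ra-C\tau^{-1}(d/R)^2\|v\|^2.$$
As $d^2\ll\tau$, the claim follows.

Apply Lemma \ref{poincare} to $v$ with $\lambda=\rho$, and write $v=Y^\perp+v'$. By \eqref{Xbound},
$$|\la f',\psi v'\ra|\lesssim\rho\|\psi f\|E_R^{1/2}.$$
For the other part, use \eqref{amb} with the test field $Y_1=\psi Y$. It shows that $\la f',Y_1^\perp\ra$ equals
$$\la f,(Y_1-\mathsf mY_1)^\perp\ra+\big[\cQ(X,Y_1)-\la\Lambda X,Y_1^\perp\ra\big]+\big[\la K^\perp,Y_1^\perp\ra_Z-\la K^\perp,Y_1^\perp\ra\big].$$
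The first term is at most $C\rho\|\psi f\|(\|Y\|_{H^1}+\|Y\|/R)$. By \eqref{Lambda}, \eqref{Xbound} and \eqref{sob}, the other two are $\lesssim\tau^\e\|\psi f\|\|v\|$. Since $\tau^\e R=\rho$, all three are $\lesssim\rho\|\psi f\|E_R^{1/2}$. So \eqref{CT} gives $E_R^{1/2}\lesssim\rho\|\psi f\|$, and
$$\|\psi R^{-2}u\|\lesssim\tau^\e\|\psi f\|.$$

We have solved the equation up to the error $R^{-2}u$, and this error has less than half the weighted norm of $f$. Summing the Neumann series gives an exact solution $(u,X,K)$. It satisfies \eqref{Xbound} and $\|\psi u\|\le R^2\|\psi f\|$.

If $|f|\le1$, then $\|\psi f\|\le CR^{(n-\e)/2}$. Put $\lambda=s\tau^\e$. Since $x_0$ is arbitrary, we obtain
\begin{equation}\label{avg}
\|X\|_{C^{2,\alpha}}+|K|+|\cM u|+\tau^{-1}\sup_{x_0}\Big(\lambda^{-n}\int_{B_{C\lambda}(x_0)}|u|\,d\mu\Big)\lesssim\tau^{-C'\e}.
\end{equation}

\smallskip
\emph{Step 3: from averages to single blocks.} Let $B_1^\lambda u$ be the restriction to $\cS$ of $B_1\tilde u$, mollified at scale $\lambda$ in the variable $x$. It is bounded by a constant times the average in \eqref{avg}. Put $T=B_0-B_1^\lambda-\tau\cB$. This operator is bounded on $L^\infty$. By Proposition \ref{config}(c) and Lemma \ref{averaging},
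$$|\la Tu,v\ra|\le C\tau^{\e/6}\|u\|_s\|v\|_s.$$

Let $\mathcal G=(B_0-\tau\Delta)^{-1}$, which acts on each block separately. By the maximum principle and the gradient estimate,
$$\|\mathcal Gg\|_\infty+s\|\nabla\mathcal Gg\|_\infty\le C\|g\|_\infty.$$
Also $\|\mathcal GTu\|_s\le C\tau^{\e/6}\|u\|_s$. Iterating the identity $u=\mathcal G(\tau\cM u+B_1^\lambda u)+\mathcal GTu$, we find
$$\|u\|_\infty\le C_j\big(\tau\|\cM u\|_\infty+\|B_1^\lambda u\|_\infty\big)+\|(\mathcal GT)^ju\|_\infty.$$

Let $a=\|u\|_\infty+\tau\|\cM u\|_\infty$, so that $\|u\|_s\le Ca$. On each block the field $(\mathcal GT)^ju$ has $L^2$ norm at most $C_jN^{1/2}\tau^{j\e/6}a$, and gradient at most $C_ja/s$. Since $N=\tau^{-O(1)}$, interpolation shows that its supremum is at most $\tau a$, for a large $j$ independent of $\tau$. Therefore $\|u\|_\infty\lesssim\tau^{1-C'\e}$ by \eqref{avg}.

The bounds on $\nabla u$ and $\nabla^2u$ follow from Schauder estimates at scale $s$ for $\Delta u=\cB u-\cM u$.
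\end{proof}

\section{Gluing}\label{gluing}

\subsection{The first approximation}
In the chart $e_\nu$, let $x$ be the coordinate on the tangent plane at the end $p_{\nu,a}$. The block is the graph of a function $q_a=O(|x|^2)$. For $|x|\ge R_0\tau$, with $R_0$ fixed, the corresponding end of $\J_\nu$ is the graph of
$$h_a=\tau^{k-1}\sff_{\nu,a}\Gamma+O(\tau^k|x|^{1-k}).$$

Remove from $\cS$ the discs $|x|\le R_0\tau$ about all the ends, and insert the cores of the $\J_\nu$. This gives a closed manifold $\Sigma$. Let $\zeta$ be $0$ on the cores, $1-\chi(|x|/4R_0\tau)$ near the ends, and $1$ elsewhere. Write $\chi_b=\chi(|x|/b)$, extended by $1$ on the cores.

Define an immersion $F_0:\Sigma\to M$ as follows. On a core it is $e_\nu(\J_\nu)$. Near an end it is
$$e_\nu\big(x+\chi_bh_a(x)+\zeta q_a(x)\big).$$
Elsewhere it is the inclusion of the blocks. Let $U_\nu$ be the core of $\nu$ together with the regions $|x|\le4b$ of its ends. These sets are disjoint. Fields on $\cS$ are regarded as fields on $\Sigma$ after multiplication by $\zeta$.

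Let $r$ be $\tau$ plus the distance to the nearest end on the same block, with $r=\tau$ on the cores. Define
$$\omega=1+\tau^{k-1}r^{-k},\qquad\bar\omega=\min(\omega,\tau^{-1/2}).$$
The two weights are comparable outside the sets $U_\nu$. On $U_\nu$ we have
\begin{equation}\label{small}
(\tau/r)^{k-1}\tau^{-1/2}\le Cb\tau^{-1/2}\omega\le\tau^c\omega.
\end{equation}
By Proposition \ref{config}(a), on balls of a block,
\begin{equation}\label{mass}
\int_{B_\lambda}\omega\lesssim\lambda^k+\ell^k,\qquad\int_{B_\lambda}\bar\omega\lesssim\min(\lambda^k\tau^{-1/2},\lambda^k+\ell^k).
\end{equation}

Let $\|f\|_0$ be the best constant in $|f|\le C\omega$. Let $\|V\|_2$ be the best constant in the two bounds $|V|+|\nabla V|\le C$ and $|\nabla^2V|\le C\omega$. Both include H\"older seminorms as in \ref{conv}. We write $f\equiv f'$ if $|f-f'|\lesssim\tau^c\omega$.

\subsection{The mean curvature operator}
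We consider immersions $F=\pi(F_0+\zeta h)$, where $h$ is a normal field on $\cS$ with
\begin{equation}\label{h}
|h|\lesssim\tau^{1+c},\qquad|\nabla h|\lesssim\tau^c,\qquad|\nabla^2h|\lesssim\bar\omega.
\end{equation}
Let $V$ be a field along $F$ that is tangent to $M$, but not necessarily normal to $F$. Let $\cH(V)$ be the projection to the normal bundle of $F$ of the mean curvature of $\pi(F+V)$. Let $D\cH$ be the derivative of $\cH$ at $0$.

In coordinates, the mean curvature of an immersion $F$ is a linear function of $\partial^2F$, with coefficients smooth in $(F,\partial F)$. Here $|\partial^2F|\lesssim\omega$. Consequently $\|D\cH V\|_0\lesssim\|V\|_2$, and for $\|V\|_2,\|V'\|_2$ small,
\begin{equation}\label{quad}
\|\cH(V)-\cH(V')-D\cH(V-V')\|_0\lesssim(\|V\|_2+\|V'\|_2)\|V-V'\|_2.
\end{equation}
The pointwise form of the quadratic estimate is that $|\cH(V)-\cH(0)-D\cH V|$ is $\lesssim(|V|+|\partial V|)(|\partial^2V|+\omega|V|+\omega|\partial V|)$. Allowing tangential $V$ is what lets us move a junction by much more than its size.

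\subsection{Lemma}\label{compare}
{\it The following statements are local.
\begin{enumerate}
\item[(a)] On $U_\nu$, if $|V|\lesssim\tau$, $|\partial V|\lesssim(\tau/r)^{k-1}$ and $|\partial^2V|\lesssim\omega$, then $D\cH V\equiv L_\nu V$, where $L_\nu$ is the Jacobi operator of $\J_\nu$.
\item[(b)] If $u$ is a field on $\cS$ with $|u|+|\nabla u|\lesssim\tau^c$ and $|\nabla^2u|\lesssim\bar\omega$, and $|u|\lesssim\tau^{1+c}$ where $\zeta\ne1$, then $D\cH(\zeta u)\equiv(\Delta u)^\perp$.
\end{enumerate}}

\begin{proof}
In the chart $e_\nu$, the map $F$ differs on $U_\nu$ from the inclusion of $\J_\nu$ by a field $\mathbf q$ with $|\partial\mathbf q|\lesssim\tau^c$ and $|\partial^2\mathbf q|\lesssim\tau^{-1/2}+\tau^c\omega$. The metric is Euclidean up to $O(r)$ and has bounded derivatives. So the error in (a) is
$$\lesssim\tau^c\big(|\partial^2V|+\omega|\partial V|\big)+\tau^{-1/2}|\partial V|+\omega|V|,$$
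and we use \eqref{small}.

Where $\zeta=1$, the map $F$ differs from the inclusion of the block by a field $\mathbf h$ with $|\partial\mathbf h|\lesssim(\tau/r)^{k-1}+\tau^c$ and $|\partial^2\mathbf h|\lesssim\omega$. The error in (b) is $\lesssim|\partial\mathbf h|\bar\omega+\omega(|u|+|\nabla u|)$, and \eqref{small} applies again. Where $\zeta\ne1$, the weight $\omega$ is comparable to $1/\tau$, and both sides are $\lesssim\tau^{c-1}$.
\end{proof}

Near an end put $\vartheta_{\nu,a}=\Delta((\chi_b-1)\Gamma)$, computed in the coordinate $x$. This function has integral one and size $O(b^{-k})$, and it is supported in $b/2\le|x|\le b$.

\subsection{Lemma}\label{smear}
{\it Let $g$ be a normal field on $\cS$ with $|g|\lesssim\bar\omega$. Then $|\sigma g|\lesssim1$, the field $\Gamma_dg$ satisfies \eqref{h}, and
$$D\cH(\zeta\Gamma_dg)\equiv\sigma g-g.$$
If $g=\sum\vartheta_{\nu,a}\mathsf b_{\nu,a}$ with $|\mathsf b_{\nu,a}|\lesssim\tau^{k-1}$, then $|\sigma g-\sum\varphi_d(\cdot,p_{\nu,a})\mathsf b_{\nu,a}|\lesssim\tau^c$.}

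\begin{proof}
Sum \eqref{mass} over dyadic radii $\lambda\le d$. This gives $|\sigma g|\lesssim1$, and
$$|\Gamma_dg|\lesssim d^2+b^2\tau^{-1/2}\lesssim\tau^{7/6},\qquad|\nabla\Gamma_dg|\lesssim d+b\tau^{-1/2}\lesssim\tau^{1/3}.$$
To bound $\nabla^2\Gamma_dg$ at a point, use Schauder estimates on the ball of radius $\min(d,\max(r,b)/2)$, where $\bar\omega$ is essentially constant. By \eqref{mass}, each larger dyadic annulus contributes $\lesssim\bar\omega$. This proves \eqref{h}.

The error kernel in $\Delta\Gamma_d=\sigma-\operatorname{Id}$ contributes $\lesssim\tau^{7/6}$, so Lemma \ref{compare}(b) gives the formula for $D\cH$. The last assertion holds because $b/d\le\tau^c$.
\end{proof}

\subsection{The approximate solution}
Where $\chi_b=1$, the mean curvature of $F_0$ is $O(1+r\omega)$, and so it is $\equiv0$. Where $\chi_b$ varies, the leading term comes from cutting off $h_a$. Thus
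$$H(F_0)\equiv g_0:=H_{\cS}+\tau^{k-1}\sum\vartheta_{\nu,a}\sff_{\nu,a}.$$
By Lemma \ref{smear} and Proposition \ref{config}(b), $\sigma g_0\equiv0$.

We now fix $h=\Gamma_dg_0$ and $F=\pi(F_0+\zeta h)$. Apply Lemma \ref{smear} and the pointwise quadratic estimate at $F_0$. They give $H(F)\equiv g_0+(\sigma g_0-g_0)$, that is,
\begin{equation}\label{error}
\|H(F)\|_0\lesssim\tau^c.
\end{equation}

We record how close $F$ is to $\cS$. The field $\mathbf h$ in the proof of Lemma \ref{compare} satisfies $|\mathbf h|\lesssim\tau$. On each ball of radius $d$ in a block,
\begin{equation}\label{tilt}
d^{-k}\int|\partial\mathbf h|\lesssim d,
\end{equation}
and the adjoining regions where $\zeta\neq1$ have total volume $\lesssim\tau d^k$. Indeed, each of the $O((d/\ell)^k)$ ends contributes $O(\tau^{k-1}b)$ to the integral, and the kernel $\nabla\Gamma_d$ has $L^1$ norm $O(d)$.

The next two lemmas connect $D\cH$, from now on taken at this $F$, with the spring equation.

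\subsection{Lemma}\label{reduce}
{\it There are linear maps that assign to a normal field $f$ on $\Sigma$ a field $V_f$ along $\Sigma$ and a normal field $\mathfrak rf$ on $\cS$. If $\|f\|_0\le1$, then
$$\|V_f\|_2\lesssim1,\qquad|\mathfrak rf|\lesssim1,\qquad D\cH V_f\equiv f-\mathfrak rf.$$
The values of $V_f$ and $\mathfrak rf$ at a point depend only on $f$ within distance $2d$ in $M$. If $f^*(x)$ denotes the norm $\|f\|_0$ taken over $F^{-1}(B_{\rho/2}(x))$, then
\begin{equation}\label{force}
\Big|N^{-1}\int_\Sigma\la f,Y\ra-\la\mathfrak rf,Y^\perp\ra\Big|\lesssim\tau^c\int_Mf^*Y^\#.
\end{equation}}

\begin{proof}
Regard $\chi_bf$ as a normal field on $\J_\nu$, by projection. Solve $L_\nu\phi_\nu=\chi_bf$, using nondegeneracy with $\beta=k-2-\alpha$. On $U_\nu$ we get
$$|\partial^j\phi_\nu|\lesssim\tau^{k-1}r^{2-k-j}\qquad(j\le2).$$
Then $L_\nu(\chi_{2b}\phi_\nu)=\chi_bf+f_\nu$, where $f_\nu$ is supported in $b\le|x|\le2b$ and $|f_\nu|\lesssim\bar\omega$.

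Let $g$ be the projection of $(1-\chi_b)f-\sum f_\nu$ to the normal bundle of $\cS$. Then $|g|\lesssim\bar\omega$ and
$$f\equiv g+\sum_\nu L_\nu(\chi_{2b}\phi_\nu).$$
Set $V_f=\sum\chi_{2b}\phi_\nu-\zeta\Gamma_dg$ and $\mathfrak rf=\sigma g$. The first assertions follow from Lemmas \ref{compare}(a) and \ref{smear}.

Constant vectors are Jacobi fields of $\J_\nu$, so $L_\nu(\chi_{2b}\phi_\nu)$ is orthogonal to them. Its $L^1$ norm is $\lesssim\tau^{k-1}$, and $Y$ varies by $O(b/\rho)Y^\#$ on $U_\nu$. Similarly $|\sigma Y^\perp-Y^\perp|\le C(d/\rho)Y^\#$. Summing with \eqref{mass} gives \eqref{force}.
\end{proof}

\subsection{Lemma}\label{transplant}
{\it There is a linear map $u\mapsto V^u$ from normal fields on $\cS$ to fields along $\Sigma$ with the following property. If $|u|\le\tau$, $|\nabla u|\le s$ and $|\nabla^2u|\le1$, then $\|V^u\|_2\lesssim1$ and $D\cH V^u\equiv-\cM u$.}

\begin{proof}
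Let $u_a$ be the value $u(p_{\nu,a})$, regarded as a constant vector in the chart $e_\nu$. Let $\phi_\nu$ be the Jacobi field \eqref{jacobi} of $\J_\nu$ with limits $\mathbf u=(u_a)$. Put
$$V'=\zeta u+\sum_\nu\chi_b(\phi_\nu-\zeta u_a).$$
On $U_\nu$ this is the sum of $\zeta(u-u_a)$ and $\phi_\nu+(\chi_b-1)(\phi_\nu-\zeta u_a)$. Lemma \ref{compare}(b) applies to the first term and Lemma \ref{compare}(a) to the second. Since $L_\nu\phi_\nu=0$, the expansion \eqref{jacobi} gives
$$D\cH V'\equiv\Delta u+g,\qquad g=-\tau^{k-2}\sum\vartheta_{\nu,a}(\sC_\nu\mathbf u)_a.$$
We have $|l_\nu u-\mathbf u|\le Cds\le\tau^{1+c}$. So $\sigma g\equiv-\cB u$ by Lemma \ref{smear}. Take $V^u=V'+\zeta\Gamma_dg$.
\end{proof}

\subsection{Proposition}\label{inverse}
{\it There is a linear map $f\mapsto(V,K)$, with $K\in\kk$, such that
$$D\cH V-K^\perp=f,\qquad\|V\|_2+|K|\lesssim\tau^{-C'\e}\|f\|_0.$$}

\begin{proof}
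For a vector field $X$ on $M$ define $\Lambda X=-\mathfrak r(D\cH X)$. We check \eqref{Lambda}. The first bound follows from Lemma \ref{reduce}.

For the second, differentiate the first variation formula along $\pi(F+tX+t'Y)$. With $q$ as in \ref{secvar},
$$-\int_\Sigma\la D\cH X,Y\ra=\int_\Sigma q+O\Big(\int_\Sigma|H(F)|\,(|X|+|\nabla X|)\,|Y|\Big).$$
After division by $N$, the error term is $\lesssim\tau^c\int X^*Y^\#$, by \eqref{error} and \eqref{mass}. We now replace $N^{-1}\int_\Sigma q$ first by $\int_\cS q\,d\mu$ and then by $\int_Zq\,dz=\cQ(X,Y)$. Relative to $\int X^*Y^\#$, the errors are
\begin{itemize}
\item $d/\rho$, for the change of tangent planes, by \eqref{tilt};
\item $\tau/\rho^2=\tau^{2\e}$, for the displacement of points;
\item $\tau/\rho$, for the regions where $\zeta\ne1$;
\item $\tau^2/\rho^2$, for the passage from $\cS$ to $Z$.
\end{itemize}
Together with \eqref{force}, this proves \eqref{Lambda}.

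Given $f$ with $\|f\|_0=1$, use Proposition \ref{model} to solve $\cM u+\Lambda X+K^\perp=-\mathfrak rf$. Put
$$V=V_f+(X-V_{D\cH X})+V^u.$$
Then $\|V\|_2+|K|\lesssim\tau^{-C'\e}$. By Lemmas \ref{reduce} and \ref{transplant}, up to an error of norm $\lesssim\tau^{c-C'\e}$,
$$D\cH V=f-\mathfrak rf-\Lambda X-\cM u=f+K^\perp.$$
The normal parts of $K$ with respect to $\cS$ and to $F$ agree up to an error of the same size. For small $\e$, $\alpha$ and $\tau$ the total error is less than $1/2$, and a Neumann series removes it.
\end{proof}

\section{Proof of Theorem A}\label{final}

\subsection{Existence}
Choose $\e$ and $\alpha$ so that the losses in \eqref{quad} and Proposition \ref{inverse} are at most $\tau^{-c/8}$, and so that \eqref{error} gives $\|H(F)\|_0\le\tau^{7c/8}$. For small $\tau$, the contraction principle yields $V$ and $K\in\kk$ with
$$\cH(V)=K^\perp,\qquad\|V\|_2\le\tau^{c/2}.$$

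The map $F_1=\pi(F+V)$ is an immersion, and its tangent planes are uniformly close to those of $F$. Hence $H(F_1)=K^\perp+o(|K|)$. The first variation of a closed submanifold along a Killing field vanishes. Therefore
$$0=N^{-1}\int_\Sigma\la H(F_1),K\ra=\int_Z|K^\perp|^2\,dz+o(|K|^2),$$
and $K=0$. So $F_1$ is a minimal immersion of class $C^{2,\alpha}$. It is smooth after reparametrization.

By \eqref{tilt}, the varifolds $N^{-1}F_1(\Sigma)$ converge to $\int S_y\,dy$ as $\tau\to0$.

\subsection{Connectedness}
We claim that one component of $\Sigma$ carries a fraction $1-o(1)$ of the volume. Suppose not. Then, along a sequence $\tau\to0$, there is a union of components whose fraction of the volume stays away from $0$ and $1$. Let $\theta_\tau$ be the indicator function of the corresponding blocks. It takes the same value at all the ends of a junction.

For a smooth vector field $X$, the energy $E(\theta_\tau X^\perp)$ is bounded, by \eqref{soft}. Apply Lemma \ref{poincare} with $\lambda=s$, and then Rellich's theorem. Along a subsequence, $\tilde\theta_\tau X^\perp\to Y^\perp$ in $L^2(Z)$ for some $Y\in H^1$. Doing this for finitely many $X$ that span $TM$, we find that $\tilde\theta_\tau$ converges in $L^2(Z)$ to an indicator function $\theta$, with $\theta X^\perp=Y^\perp$.

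A set of planes of positive measure has no common nonzero vector. So on almost every fibre either $Y=X$ or $Y=0$, and $\theta$ depends only on $x$. Then $\theta X\in H^1$ for each of our fields $X$. This forces $\theta$ to be constant, which is a contradiction.

The normalized varifolds of the large components thus converge to a multiple of $\int S_y\,dy$. By Proposition \ref{blocks} this can be taken arbitrarily close to $dG$. A diagonal argument proves Theorem A. \qed

\section{Appendix: Construction of the junctions}\label{appendix}

We prove Proposition \ref{junction}, working first in $\R^{k+1}$. The gluing is in the spirit of \cite{FakhiPacard}. The nondegeneracy we need is stronger than theirs, and we obtain it from Sard's theorem.

\subsection{The catenoid}
Let $\mathcal C$ be the $k$-dimensional catenoid with vertical axis $e$. It has two planar ends, because $k\ge3$. Its Gauss map $\mathbf n$ is a local diffeomorphism.

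We separate variables in the Jacobi equation. The rotationally symmetric Jacobi fields come from vertical translation and from scaling. They have opposite parity and nonzero limits, so no combination of them decays. In the first angular mode the solutions come from horizontal translations, which decay, and from rotations, which grow. The radial profile of the translations is positive, and comparison with it excludes decaying solutions in the higher modes.

So the decaying Jacobi fields are the horizontal translations. On each end they behave like nonzero multiples of $x_i/|x|^k$. Fix $0<\beta<k-2$. By Green's formula, $L$ maps onto $C^{0,\alpha}_{\beta+2}$ once we add to $C^{2,\alpha}_\beta$ the affine functions on one end, cut off to that end. The same holds if we allow growth like $r^{-\beta}$ for the solution, and $r^{-\beta-2}$ for the data, at finitely many punctures.

\subsection{Adding ends}
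Choose $x_1,\dots,x_k\in\mathcal C$ such that the horizontal parts of the $\mathbf n(x_j)$ are linearly independent. Let $t_j$ be near $1$ and let $\eta$ be small. At $x_j$ place a catenoid of size $\eta t_j$, with one end asymptotic to $T_{x_j}\mathcal C$. Attach this end to $\mathcal C$ by adding the two graph functions, as in Section \ref{gluing}, but now cut off its tail at a fixed small radius. The other end remains free. We obtain a hypersurface with $m=k+2$ ends.

Let $r$ be comparable to $\eta+|x-x_j|$ on and near the $j$-th small catenoid, and to $1+|x|$ elsewhere. The mean curvature is supported where the attachments were made, and there it is $O(\eta^{k-1}r^{1-k})$.

Measure perturbations with the weight $r^{-\beta}$ and forcing terms with the weight $r^{-\beta-2}$. On every end, write perturbations as variations of the graph function and allow an affine term. On a small end, the term $a_0+a_1\cdot(x-x_j)$ is given the norm $\eta^\beta|a_0|+\eta^{\beta+1}|a_1|$.

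The linearized operator has a right inverse that is bounded uniformly in $\eta$. To see this, split the data at $r=\eta^{1/2}$ on each attached end. Solve on the small catenoids, using affine terms only on their free ends, and on the punctured $\mathcal C$. Patch the solutions with cutoffs that are logarithmic in $r$ on $\eta^{3/4}<r<\eta^{1/4}$. The error tends to zero with $\eta$, and a Neumann series removes it.

The mean curvature has norm $O(\eta^{\beta+2}+\eta^{k-1})$. The quadratic terms have norm at most $C\eta^{-\beta-1}$ times the square of the norm of the perturbation. Since
$$\eta^{-\beta-1}(\eta^{\beta+2}+\eta^{k-1})\to0,$$
the contraction principle gives a connected minimal hypersurface $\J$ with $m$ planar ends. Its linearized operator is still onto.

For fixed $\eta$, the hypersurface $\J$ depends smoothly on $(x_j,t_j)$, because the right inverses can be chosen smoothly by a partition of unity. As $\eta\to0$ it converges to $\mathcal C$ away from the $x_j$, and after rescaling at $x_j$ it converges to the small catenoid. The normals of its ends satisfy $\mathbf n_\pm\to e$ and $\mathbf n_j\to\mathbf n(x_j)$. Since flux is homological, the forces satisfy
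$$\sff_\pm=\mp(\kappa+o(1))\mathbf n_\pm,\qquad\sff_j=-(\kappa+o(1))(\eta t_j)^{k-1}\mathbf n_j,$$
for a constant $\kappa>0$. Here $+$ denotes the upper end of $\mathcal C$, and the small necks are placed on the side of $\mathbf n$. The affine planes of the two large ends converge to those of $\mathcal C$. Consequently, for small $\eta$,
\begin{equation}\label{neg}
\sum_a\la\sff_a,\gamma_a\ra<0.
\end{equation}

The $k+2$ normals span $\R^{k+1}$. Their only linear relation is therefore $\sum\sff_a=0$, and all its coefficients are nonzero. So any $k+1$ of them are independent, which is (i).

\subsection{Nondegeneracy}
Rotate $\J$ by a $k$-parameter family of rotations $O$ that moves $e$ over a neighborhood of itself. Let $\mathbf n_-'$ be the component of $\mathbf n_-$ orthogonal to $\mathbf n_+$, and consider
$$(x_j,t_j,O)\longmapsto(\mathbf n_1,\dots,\mathbf n_k,\mathbf n_+,\eta^{1-k}\mathbf n_-').$$
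Both sides have dimension $k(k+2)$. By the balance of forces, as $\eta\to0$ this map converges uniformly to the map whose components are $O\mathbf n(x_j)$, $Oe$, and $O$ applied to the horizontal part of $\sum t_j^{k-1}\mathbf n(x_j)$.

The limit is a local diffeomorphism. So for small fixed $\eta$ the image contains an open set, by degree theory. By Sard's theorem the map has a regular point, and we take $\J$ at such a point.

Consider the Jacobi fields of $\J$ that are asymptotic to affine functions. They form a space of dimension $m(k+1)$. Indeed the operator with affine terms is onto, and the operator without them has index zero.

Differentiating the family produces such fields with arbitrary linear parts. Translations produce a $(k+1)$-dimensional space of constant parts, all orthogonal to $\sff$. Scaling produces the constant part $(P_a^\perp\gamma_a)_a$, which by \eqref{neg} is not orthogonal to $\sff$. Hence every collection of $m$ affine functions occurs. By the dimension count, a Jacobi field with zero affine parts vanishes. So $\J$ is nondegenerate.

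\subsection{The capacity matrix}
Scaling $\J$ by $\lambda$ multiplies $\gamma$ by $\lambda$ and $\sff$ by $\lambda^{k-1}$. Writing $\gamma$ also for its normal components, we get $\sC\gamma=-(k-1)\sff$. So $\la\sC\gamma,\gamma\ra>0$ by \eqref{neg}. The translations have codimension one, and (ii) follows in $\R^{k+1}$.

Finally, regard $\J$ as a submanifold of $\R^n$. In each additional direction the Jacobi operator is the Laplacian of $\J$, which has no decaying kernel. There $\la\sC\mathbf u,\mathbf u\ra$ is the Dirichlet energy of the harmonic function with limits $u_a$. Since $\J$ is connected, this vanishes only when all the $u_a$ are equal.

Thus $\J$ is nondegenerate in $\R^n$ and satisfies (i) and (ii). By \ref{ends} it extends to a family over an open set $\mathcal O$. Condition (i) is open. So is (ii), because the $n$-dimensional space of translations always lies in the kernel. \qed

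\end{document}
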